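\documentclass{article}
\usepackage{amsmath,amssymb}

\newenvironment{prf}{\par\noindent{\bf Proof.}}{\par\rightline{$\Box$}}
\numberwithin{equation}{section}
\newtheorem{theo}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{ex}[equation]{Example}
\newtheorem{rem}[equation]{Remark}
\newtheorem{defin}{Definition}

\def\C{\mathbb C}\def\Q{\mathbb Q}\def\Z{\mathbb Z}\def\P{\mathbb P}
\def\F{\mathbb F}\def\A{\mathbb A}
\def\cO{\mathcal O}\def\cW{\mathcal W}\def\cM{\mathcal M}\def\cH{\mathcal H}
\def\m{\mathfrak m}\def\q{\mathfrak q}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\depth}{depth}
\DeclareMathOperator{\Hilb}{Hilb}

\title{Cohen--Macaulay property of Lagrangian\\ and legendrian varieties}
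\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
I show that on a Lagrangian variety which is smooth in codimension 2 every reflexive square root of the canonical sheaf is Cohen--Macaulay. This gives a vanishing theorem for smooth legendrian subvarieties of projective space. In particular, those with Picard number one have Cohen--Macaulay section rings, and in each dimension $n\ge2$ only finitely many of them are projectively normal.
\end{abstract}

\tableofcontents

\section{Introduction}

The principal theorem of this article concerns the depth of Lagrangian singularities. Take a Lagrangian subvariety of a complex symplectic manifold, with singular locus of codimension at least 3, and let $\Lambda$ be its normalisation. Then \emph{every reflexive sheaf of rank one on $\Lambda$ whose rational first Chern class is half of the canonical class is Cohen--Macaulay} (theorem \ref{main}). In particular, if $\Lambda$ is $\Q$-Gorenstein, then it is Cohen--Macaulay. The proof goes through characteristic $p$, where the Weyl algebra deforms the Frobenius image of a line bundle to a trivial bundle. As a result, the dimension of a local cohomology group turns out to be at least a proper multiple of itself.

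For cones this is a vanishing theorem. If $X^n\subset\P^{2n+1}$ is smooth and legendrian, $H$ is the hyperplane class and $B$ is a line bundle of class $\frac12K_X+\lambda H$ with $\lambda\in\Q$, then
$$H^i(X,B)=0\quad\text{for }0<i<n.$$
No positivity of $B$ is needed.

Buczy\'nski \cite{Bu1} proved that the smooth legendrian varieties generated by quadrics are homogeneous. Without an assumption on the equations there are many more, including Calabi--Yau varieties and varieties of general type \cite{Bu2}. The main general restrictions on them have been the Chern class identities of Landsberg and Manivel \cite{LM}. The vanishing theorem shows that one property of the homogeneous examples persists whenever $K_X$ is proportional to $H$: the section ring is Cohen--Macaulay. For such varieties of dimension at least 2, I deduce a positive answer to the extension question of \cite{Bu2} and a finiteness theorem.

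The article is arranged in the following way.

Section \ref{definitions} fixes the terminology.

Section \ref{weyl} contains the argument in characteristic $p$. A reader who wants only the idea should go there directly.

Section \ref{reduction} carries an isolated analytic singularity to characteristic $p$, and section \ref{singularities} completes the proof by induction on the dimension.

Section \ref{examples} compares the theorem with earlier work and tests its assumptions. It also derives the Cohen--Macaulay property of the normalised isospectral Hilbert scheme, due to Haiman, as a special case.

Section \ref{subcanonical} gives the applications to the structure of legendrian varieties.

\section{Basic definitions}\label{definitions}

\begin{defin}
Let $\Lambda$ be a normal complex space of pure dimension $m$ and let $(M,\omega)$ be a complex symplectic manifold of dimension $2m$. A holomorphic map $\iota:\Lambda\to M$ with discrete fibres is a \textbf{Lagrangian map} if $\iota^*\omega=0$ on the smooth locus. By $\Lambda_0$ I denote the set of smooth points at which $\iota$ is an immersion. The map is \textbf{immersive in codimension 2} if $\Lambda\setminus\Lambda_0$ has codimension at least 3.
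\end{defin}

The normalisation of a Lagrangian subvariety which is smooth in codimension 2 is such a map. The canonical bundle of $\Lambda_0$ is denoted by $K$.

\begin{defin}
A coherent reflexive sheaf $B$ of rank one on $\Lambda$ is \textbf{half-canonical} if every point has a neighbourhood $U$ such that
$$2c_1(B)=c_1(K)\quad\text{in }H^2(U\cap\Lambda_0,\Q).$$
It is \textbf{Cohen--Macaulay} if all its stalks have depth $m$.
\end{defin}

\begin{defin}
Let $V$ be a symplectic vector space of dimension $2n+2$. An irreducible variety $X\subset\P(V)$ is \textbf{legendrian} if its affine cone is Lagrangian. Its \textbf{section ring} is $R(X)=\bigoplus_{j\ge0}H^0(X,\cO(j))$. I call a smooth $X$ \textbf{subcanonical} if $K_X$ is numerically equivalent to a rational multiple of $H$.
\end{defin}

So every smooth $X$ with Picard number one is subcanonical. As usual, $X$ is projectively normal if the polynomials on $V$ map onto $R(X)$. It is arithmetically Cohen--Macaulay if in addition $R(X)$ is Cohen--Macaulay.

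\begin{rem}\label{substitution}
Let $x_j,\xi_j$ be linear Darboux coordinates. For a set $J$ of indices, the \textbf{substitution}
$$(x_j,\xi_j)\mapsto(\xi_j,-x_j)\ \text{ for }j\in J,\qquad f\mapsto f-\sum_{j\in J}x_j\xi_j$$
preserves the form $\sum\xi_jdx_j-df$. Over any field, given a Lagrangian subspace, there is a substitution after which the $x_j$ are coordinates on that subspace \cite[\S41]{Arnold}.
\end{rem}

I will use Grothendieck's finiteness theorem \cite[9.5.2]{BS} twice.

\begin{theo}\label{finiteness}
Let $C$ be a quotient of a regular noetherian ring, $\mathfrak a$ an ideal and $B$ a finitely generated module. Suppose that
$\depth B_{\mathfrak p}+\operatorname{ht}((\mathfrak a+\mathfrak p)/\mathfrak p)\ge r$
for all primes $\mathfrak p\not\supset\mathfrak a$. Then $H^i_{\mathfrak a}(B)$ is finitely generated for $i<r$.
\end{theo}

\section{Weyl algebras}\label{weyl}

\subsection{Notation and assumptions}

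In this section $p$ is an odd prime and $k=\overline{\F}_p$. Let $(R,\m)$ be the completed local ring of a normal $k$-variety of dimension $m\ge3$ at a point outside which the variety is smooth. Put $Y=\Spec R\setminus\{\m\}$. The module $\Omega$ of K\"ahler differentials of $R$ is finitely generated, and it is locally free of rank $m$ on $Y$. Let $K=\det\Omega_Y$ and let $F$ be the absolute Frobenius.

Fix $x_1,\dots,x_m,\xi_1,\dots,\xi_m,f\in\m$ and put
$$\tau=\sum\xi_jdx_j-df\in\Omega.$$
Throughout the section I assume:
\begin{itemize}
\item[(a)] $\tau$ vanishes on $Y$, and the forms $dx_j,d\xi_j$ generate $\Omega_Y$;
\item[(b)] there are a flat $\Z/p^2$-algebra $\tilde R$ with $\tilde R/p=R$ and liftings of $x_j,\xi_j,f$ such that $\sum\xi_jdx_j-df\in\Omega_{\tilde R/\Z}$ vanishes outside the closed point;
\item[(c)] $dR+\m^{p-1}\Omega$ contains no non-zero torsion element of $\Omega$.
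\end{itemize}

\begin{lem}\label{coordinates}
Every point of $Y$ has an affine neighbourhood $U$ on which, after a substitution, the $dx_j$ form a basis of $\Omega_U$. The $x_j$ are then a $p$-basis: the monomials with exponents less than $p$ form a basis of $F_*\cO_U$.
\end{lem}
\begin{prf}
By (a), the dual of a fibre of $\Omega_Y$ is a Lagrangian subspace of the standard symplectic space over the residue field. So remark \ref{substitution} gives the first claim. The extension $\cO_U^p[x]\subset\cO_U$ is finite, radicial and unramified, hence trivial. Thus $p^m$ monomials generate $F_*\cO_U$, which has rank $p^m$.
\end{prf}

\begin{defin}
The \textbf{Weyl algebra} $\cW$ is the algebra over the polynomial ring $R[\hbar]$ with generators $X_j,\Xi_j$ and relations
$$[X_i,X_j]=[\Xi_i,\Xi_j]=0,\quad[\Xi_i,X_j]=\delta_{ij}\hbar,\quad X_j^p=x_j,\quad\Xi_j^p=\xi_j.$$
\end{defin}

This is the usual Weyl algebra, pulled back from the spectrum of its centre. It is free of rank $p^{2m}$, and $\cW[\hbar^{-1}]$ is an Azumaya algebra \cite[\S2.2]{BMR}. The relations are preserved by a substitution, applied also to $X_j,\Xi_j$.

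\subsection{Splitting}

For elements $a,b$ of a commutative $\F_p$-algebra $C$, let $(a,b)\in\Br C$ be the class of the algebra generated by $P,Q$ with $P^p=a$, $Q^p=b$ and $[P,Q]=1$. The next lemma goes back to Knus, Ojanguren and Saltman \cite{KOS}.

\begin{lem}\label{brauer}
The rule $a\,db\mapsto(a,b)$ defines an additive map $\beta:\Omega_{C/\F_p}\to\Br C$. It satisfies $\beta(db)=0$ and $\beta(a\,db)=\beta(a^pb^{p-1}db)$.
\end{lem}
\begin{prf}
The group $\Omega_{C/\F_p}$ is generated by the symbols $a\,db$, subject to biadditivity and the Leibniz rule. So all claims are identities in at most three elements of $C$, and it suffices to check them for the variables of $\F_p[a,b,c]$. This ring is regular, so its Brauer group embeds in that of its fraction field. Over a field $(a,b)$ is the cyclic algebra $[ab,b)$, because $(QP)^p-QP=ab$. For cyclic algebras the identities are classical \cite[\S9.2]{GS}.
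\end{prf}

\begin{lem}\label{exact}
The form $\gamma=\sum\xi_j^px_j^{p-1}dx_j-f^{p-1}df$ equals $dg$ for some $g\in R$.
\end{lem}
\begin{prf}
I use local liftings of Frobenius, as Deligne and Illusie do \cite{DI}. Let $U\subset Y$ be an affine open set with a $p$-basis and let $\tilde U$ be the corresponding open subscheme of $\Spec\tilde R$. A ring with a $p$-basis is formally smooth \cite[\S1.1]{dJ}, so Frobenius lifts to $\tilde U$. Write the lifting as $b\mapsto b^p+p\,\delta(b)$ with $\delta:\cO_{\tilde U}\to\cO_U$. Then
$$\delta(a+b)=\delta a+\delta b-\frac{(a+b)^p-a^p-b^p}{p},\qquad\delta(ab)=a^p\delta b+b^p\delta a.$$
These formulae show that $b\mapsto b^{p-1}db+d\delta b$ is a derivation $\cO_{\tilde U}\to F_*\Omega_U$. Applying it to the relation in (b) gives
$$\gamma|_U=dg_U,\qquad\text{where }g_U=\delta f-\sum\xi_j^p\,\delta x_j.$$
If $\delta'$ comes from another lifting, then $\delta-\delta'$ is a derivation $\cO_{\tilde U}\to F_*\cO_U$. By (b) again, $g_U$ does not depend on the lifting.

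So the functions $g_U$ glue to $g\in H^0(Y,\cO)=R$. The form $\gamma-dg$ is torsion and lies in $dR+\m^{p-1}\Omega$. By (c) it is zero.
\end{prf}

\begin{prop}\label{split}
There is a projective $R[\hbar^{\pm1}]$-module $S$ of rank $p^m$ with $\cW[\hbar^{-1}]\simeq\End S$. As a $\cW$-module it is unique up to isomorphism.
\end{prop}
\begin{prf}
Put $u=\hbar^{-p}$, so that $du=0$. The generators $\Xi_j/\hbar$ and $X_j$ show that the Brauer class of $\cW[\hbar^{-1}]$ is $\beta(u\sum\xi_jdx_j)$. Since $u\,df$ is exact, the two lemmas give
$$\beta\Big(u\sum\xi_jdx_j\Big)=\beta(u\tau)=\beta(u^p\gamma)=\beta\big(d(u^pg)\big)=0.$$
Hence $S$ exists. Two such modules differ by an element of $\Pic R[\hbar^{\pm1}]$. This group is trivial, because $R$ is normal and local.
\end{prf}

It is essential that $S$ is projective at the singular point too.

\subsection{The limit at $\hbar=0$}

Sending $X_j$ to $x_j$ and $\Xi_j$ to $\xi_j$ defines a homomorphism of $\cO_Y$-algebras $\cW/\hbar\to F_*\cO_Y$. It is surjective by lemma \ref{coordinates}.

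\begin{prop}\label{limit}
There are a vector bundle $\cM$ on $Y\times\A^1$ and a line bundle $L$ on $Y$ such that
$$\cM|_{\hbar\ne0}\simeq S|_{Y\times(\A^1\setminus0)},\qquad\cM|_{\hbar=0}\simeq F_*L,\qquad L^2\simeq K^{1-p}.$$
\end{prop}
\begin{prf}
\emph{Local models.} Take $U$ and $x_j$ as in lemma \ref{coordinates} and let $\partial_j$ be the derivations dual to $dx_j$. By (a), $\xi_j=\partial_jf$. On $\cM_U=(F_*\cO_U)[\hbar]$ let $X_j$ act as multiplication by $x_j$ and let $\Xi_j$ act as $\xi_j+\hbar\partial_j$. Recall that a scalar $a\in R$ acts as multiplication by $a^p$. The commutation relations clearly hold. Since $\partial_j^p=0$, Jacobson's formula gives
$$(\xi_j+\hbar\partial_j)^p=\xi_j^p+\hbar^{p-1}\partial_j^p(f)+\hbar^p\partial_j^p=\xi_j^p.$$
So $\cM_U$ is a $\cW$-module, free of rank $p^m$ over $\cO_U[\hbar]$. Where $\hbar\ne0$, it is the tensor product of $S$ and a line bundle. As $U$ is regular, this line bundle comes from $U$. After shrinking $U$ around any given point, I get an isomorphism of $\cW$-modules
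\begin{equation}\label{local}
\cM_U[\hbar^{-1}]\simeq S\otimes_R\cO_U.
\end{equation}

\emph{Gluing.} Let $\kappa$ be the fraction field of $R$ and let $D=\kappa[\hbar]_{(\hbar)}$, a discrete valuation ring. One of the isomorphisms \eqref{local} gives a $\cW$-stable $D$-lattice $\Gamma\subset S\otimes\kappa(\hbar)$ with $\Gamma/\hbar\Gamma=F_*\kappa$. This quotient is a simple $\cW\otimes D$-module. Any other stable lattice can be rescaled to lie in $\Gamma$ but not in $\hbar\Gamma$, and then it equals $\Gamma$ by Nakayama's lemma. Hence the stable lattices are exactly the $\hbar^r\Gamma$.

Define $\cM$ as the sheaf of sections of $S$ which lie in $\Gamma$. Multiply each isomorphism \eqref{local} by a power of $\hbar$ so that it takes $\cM_U\otimes D$ to $\Gamma$. Since $\cO_U[\hbar^{\pm1}]\cap D=\cO_U[\hbar]$, it now identifies $\cM_U$ with $\cM|_{U\times\A^1}$. Therefore $\cM$ is a vector bundle and $\cM/\hbar$ is an invertible $F_*\cO_Y$-module. This defines $L$.

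The same rescaling proves uniqueness: a $\cW$-module which is a vector bundle on $Y\times\A^1$ and is isomorphic to $S$ where $\hbar\ne0$ is isomorphic to $\cM$.

\emph{Duality.} The algebra $\cW$ has an anti-automorphism which fixes $R$, $X_j$ and $\Xi_j$ and sends $\hbar$ to $-\hbar$. It turns the duals of $S$ and $\cM$ into left $\cW$-modules $S^\dagger$ and $\cM^\dagger$. Proposition \ref{split} gives $S^\dagger\simeq S$, hence $\cM^\dagger\simeq\cM$. At $\hbar=0$ this is an isomorphism of $F_*\cO_Y$-modules
$$F_*L\simeq\mathcal Hom(F_*L,\cO_Y)\simeq F_*(L^{-1}\otimes K^{1-p}).$$
The second isomorphism is duality for Frobenius, given by the Cartier operator $F_*K\to K$. So $L^2\simeq K^{1-p}$.
\end{prf}

\subsection{The inequality}

Fix $i$ with $0<i<m-1$. For a line bundle $B$ on $Y$ put $\ell(B)=\dim_kH^i(Y,B)$. This number is finite by theorem \ref{finiteness}.

\begin{theo}\label{inequality}
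For every line bundle $B$ on $Y$,
$$p^{2m}\,\ell(B)\le\ell\big(B^{p^2}\otimes K^{(1-p^2)/2}\big).$$
If $N=B^2\otimes K^{-1}$ has finite order in $\Pic Y$, then $\ell(B)=0$.
\end{theo}
\begin{prf}
Let $\cH=H^i(Y\times\A^1,\cM\otimes B)$. This is the $(i+1)$-st local cohomology, with support in $\m R[\hbar]$, of any coherent extension of $\cM\otimes B$. Theorem \ref{finiteness} applies with $r=m$. So $\cH$ is finitely generated over $R[\hbar]$ and killed by a power of $\m$. In particular it is finitely generated over $k[\hbar]$.

Since $S$ is flat over $R$, I have $\cH[\hbar^{-1}]=S\otimes_RH^i(Y,B)$, and this module has a filtration with $\ell(B)$ quotients $S/\m S$. So $\cH$ has rank $p^m\ell(B)$ over $k[\hbar]$. On the other hand $\cH/\hbar\cH$ embeds in
$$H^i(Y,F_*L\otimes B)=H^i(Y,L\otimes B^p).$$
Therefore $p^m\ell(B)\le\ell(L\otimes B^p)$. Applying this twice and using $L^{1+p}\simeq K^{(1-p^2)/2}$ gives the inequality.

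The bundle on its right side is $B\otimes N^{(p^2-1)/2}$. By iteration,
$$p^{2me}\,\ell(B)\le\ell\big(B\otimes N^{(p^{2e}-1)/2}\big)\quad\text{for all }e\ge1.$$
If $N$ has finite order, the right side is bounded, and so $\ell(B)=0$.
\end{prf}

\section{Reduction modulo $p$}\label{reduction}

In this section $\iota:(\Lambda,o)\to(\C^{2m},0)$ is a germ of a Lagrangian map, with $m\ge3$ and $\Lambda\setminus\{o\}\subset\Lambda_0$. Let $x_j,\xi_j$ be its components in Darboux coordinates. Let $B$ be half-canonical and put $N=B^2\otimes K^{-1}$.

An isolated singularity is algebraic \cite[thm 3.8]{Artin}. A finitely generated module over its completion which is locally free outside $o$ descends to an \'etale neighbourhood \cite[thm 3]{Elkik}. Also, finitely generated modules over a noetherian local ring are determined by their completions. So I may assume that $\Lambda$ is the germ of a normal affine variety $\Spec P$, smooth outside $o$, and that $B$ is algebraic. Write $\m$ for the ideal of $o$, $\Omega=\Omega_{P/\C}$, and $\Theta\subset\Omega$ for the torsion submodule, which is finite dimensional. The functions $x_j,\xi_j$ remain only analytic.

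Choose a projective resolution $Z\to\Spec P$ which is an isomorphism outside $o$, and whose fibre over $o$ is supported on a simple normal crossing divisor $E=\bigcup E_l$. Choose it so that $-G$ is ample for some effective divisor $G$ with support $E$.

\subsection{Preparations over $\C$}

\begin{lem}\label{preparations}\hfill
\begin{itemize}
\item[(1)] There is a holomorphic germ $f$ with $f(o)=0$ and $\tau:=\sum\xi_jdx_j-df\in\Theta$.
\item[(2)] The map $\Theta\to\Omega/(dP+\m^\nu\Omega)$ is injective for large $\nu$.
\item[(3)] A positive power of $N$ extends to a line bundle $\tilde N$ on $Z$ which is algebraically trivial on each $E_l$.
\end{itemize}
\end{lem}
\begin{prf}
(1) The pullback of $\sum\xi_jdx_j$ to a neighbourhood of $E$ is closed and vanishes at the points of $E$. Its local primitives are locally constant on $E$. Normalised to vanish on $E$, they glue to a function, which descends to $\Lambda$ by normality.

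(2) Since $\Theta$ is finite dimensional, it suffices to show that an element $\theta\in\Theta$ lying in all the spaces $dP+\m^\nu\Omega$ is zero. The solutions $g\in\m/\m^{\nu+1}$ of $dg\equiv\theta$ modulo $\m^\nu\Omega$ form an inverse system of non-empty finite dimensional affine spaces. Hence $\theta=dg$ for some $g$ in the completion of $P$. This completion is a domain, finite over a power series ring. As $dg$ is torsion, the minimal polynomial of $g$ has constant coefficients. So $g$ is constant and $\theta=0$.

(3) Extend $N$ to $Z$ in any way. For a small neighbourhood $Z'$ of $E$ the sequence
$$\textstyle\bigoplus_l\Q[E_l]\to H^2(Z',\Q)\to H^2(Z'\setminus E,\Q)$$
is exact, and $c_1(N)$ vanishes in the last group. So some $N^r(\sum a_lE_l)$ with $r>0$ has zero rational Chern class on $Z'$. A power of it is the required $\tilde N$.
\end{prf}

Since $\iota$ is an immersion outside $o$, the module generated by $dx_j,d\xi_j$ contains $\m^c\Omega$ for some $c$. Fix $\nu\ge2c+2$ satisfying (2). Replace $x_j,\xi_j,f$ by elements of $P$ which agree with them modulo $\m^{\nu+1}$, keeping $\tau$ unchanged. Then
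\begin{equation}\label{approximate}
\sum\xi_jdx_j-df-\tau\in\m^\nu\Omega,\qquad
\m^c\Omega\subset\langle dx_j,d\xi_j\rangle+\m^{c+1}\Omega.
\end{equation}
Now all the data are algebraic, but the map is only approximately Lagrangian. I will correct it after the reduction.

\subsection{Isolated singularities}

\begin{prop}\label{isolated}
The sheaf $B$ has depth $m$ at $o$.
\end{prop}
\begin{prf}
\emph{A model.} Define all the above data over a finitely generated subring $T\subset\C$, with $P_T/\m=T$. After localising $T$, I may assume that it is smooth over $\Z$, that $\nu!$ is invertible in $T$, and that:
\begin{itemize}
\item $P_T$ is flat, and its geometric fibres are normal varieties of dimension $m$, smooth outside $o$;
\item \eqref{approximate} holds over $T$, and $\tau$ is killed by a power of $\m$;
\item in each geometric fibre $Z$ and $G$ keep their properties, and lemma \ref{preparations}(2),(3) hold, with the chosen $\nu$;
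\item in each geometric fibre $B$ is invertible outside $o$ and has the same depth at $o$ as over $\C$.
\end{itemize}
These follow from generic freeness. For (2), embed $\Omega/\Theta$ in a free module with cokernel flat over $T$. Then the torsion in each fibre is the image of $\Theta$, and the map in (2) is a generically injective map of finitely generated $T$-modules. The depth is read from the Ext modules over a polynomial ring mapping onto $P$, and these generically commute with base change.

Choose a homomorphism $T\to k=\overline{\F}_p$, so that $p>\nu$. By smoothness it lifts to the ring $W_2(k)$ of Witt vectors of length 2. Let $\tilde R$ be the $\m$-adic completion of $P_T\otimes_TW_2(k)$ and let $R=\tilde R/p$. As $k$ is perfect, the modules of K\"ahler differentials of these rings are the completions of those of the algebraic models. Assumption (c) of section \ref{weyl} holds, because $p-1\ge\nu$.

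\emph{Correcting the map.} Work over $\tilde R$. Suppose that the error $\sum\xi_jdx_j-df-\tau$ lies in $\m^s\Omega$ with $s\ge\nu$. By \eqref{approximate} and Nakayama's lemma it equals $\sum(a_jdx_j+b_jd\xi_j)$ with $a_j,b_j\in\m^{s-c}$. Replace
$$x_j\ \text{ by }\ x_j+b_j,\qquad\xi_j\ \text{ by }\ \xi_j-a_j,\qquad f\ \text{ by }\ f+\sum\xi_jb_j.$$
The new error is $-\sum a_jdb_j$, which lies in $\m^{2s-2c-1}\Omega\subset\m^{s+1}\Omega$. The forms $dx_j,d\xi_j$ change by elements of $\m^{c+1}\Omega$, so the second condition in \eqref{approximate} survives. The process converges, and in the limit $\sum\xi_jdx_j-df=\tau$. Thus assumptions (a) and (b) hold.

\emph{The order of $N$.} Work over $k$. By Serre vanishing there is $s\ge1$ with $H^1(G,\cO_G(-jG))=0$ for $j\ge s$. A numerically trivial line bundle on a projective scheme over $\overline{\F}_p$ has finite order \cite[lemma 2.16]{Keel}. So a power of $\tilde N$ has a nowhere vanishing section on $sG$, and this section lifts to every $jG$. By the theorem on formal functions it comes from a section on $Z\times_{\Spec P}\Spec R$, which has no zeros since $Z$ is proper over $\Spec P$. Hence $N$ has finite order on $Y=\Spec R\setminus\{\m\}$.

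Now theorem \ref{inequality} gives $H^{i+1}_\m(B)=H^i(Y,B)=0$ for $0<i<m-1$. The depth is at least 2, since $B$ is reflexive over $\C$. So the depth equals $m$, over $k$ and therefore over $\C$.
\end{prf}

\section{Lagrangian singularities}\label{singularities}

\begin{theo}\label{main}
Let $\iota:\Lambda\to M$ be a Lagrangian map which is immersive in codimension 2. Then every half-canonical sheaf $B$ on $\Lambda$ is Cohen--Macaulay.
\end{theo}
\begin{prf}
For $m\le2$ the space $\Lambda$ is smooth, and for $m=3$ this is proposition \ref{isolated}. For $m\ge4$ I argue by induction. I cut by a hyperplane as in \cite{Bu2}, and then use a Lefschetz argument of Grothendieck and Koll\'ar \cite{Kollar}.

Fix $o\in\Lambda$. Shrinking $\Lambda$, assume that $\iota$ is a finite map to a neighbourhood of $0$ in a symplectic vector space, with $\iota^{-1}(0)=\{o\}$. Put $\Sigma=(\Lambda\setminus\Lambda_0)\cup\{o\}$. For a general vector $v$ let $u=\omega(v,\iota(\cdot))$ and $\Lambda'=\{u=0\}$. Then $\dim(\Sigma\cap\Lambda')\le m-4$, and $du\ne0$ along $\Lambda'\setminus\Sigma$ by Bertini's theorem.

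The line $\C v$ meets $\iota(\Lambda)$ near $0$ only at $0$, so the induced map $\Lambda'\to v^\perp/\C v$ is finite near $o$. It is an immersion outside $\Sigma$. Indeed, if $v$ were in a tangent space of $\Lambda_0$, then $du$ would vanish on this Lagrangian space. So the normalisation of $\Lambda'$ carries a Lagrangian map which is immersive in codimension 2.

By adjunction the reflexive pullback of $B$ is half-canonical, so it is Cohen--Macaulay by induction. Let $B'$ be its direct image on $\Lambda$. The map $B/uB\to B'$ is an isomorphism outside $\Sigma$. It is injective, because $B$ is reflexive and so $B/uB$ has no embedded primes.

Suppose that its cokernel $Q$ is non-zero at $o$, and localise $\cO_{\Lambda,o}$ at a minimal prime $\q$ of $Q$. Then $Q$ has finite length and $\operatorname{ht}\q\ge4$, so $B'$ has depth at least 3. Hence
$$H^1_\q(B/uB)\simeq Q,\qquad H^2_\q(B/uB)=0.$$
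By the second equality, $u$ acts surjectively on $H^2_\q(B)$. This module is finitely generated by theorem \ref{finiteness}, so it is zero. Also $H^1_\q(B)=0$. It follows that $H^1_\q(B/uB)=0$, a contradiction.

So $B/uB=B'$ has depth $m-1$ at $o$, and $B$ has depth $m$.
\end{prf}

\begin{cor}\label{gorenstein}
Let $\Lambda$ be the normalisation of a Lagrangian subvariety of a symplectic manifold, or of a legendrian subvariety of a contact manifold. Suppose that the subvariety is smooth in codimension 2. If $\Lambda$ is $\Q$-Gorenstein, then it is Cohen--Macaulay. If it is factorial, then it is Gorenstein.
\end{cor}
\begin{prf}
The preimage of a legendrian subvariety in the symplectisation is Lagrangian and is locally its product with $\C^*$. So it is enough to treat the Lagrangian case. There $\cO_\Lambda$ is half-canonical. If $\Lambda$ is factorial, its canonical sheaf is moreover invertible.
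\end{prf}

\begin{theo}\label{vanishing}
Let $X\subset\P^{2n+1}$ be a smooth legendrian variety. Let $B$ be a line bundle such that $2B-K_X$ is numerically equivalent to a rational multiple of $H$. Then
$$H^i(X,B(j))=0\quad\text{for all }j\in\Z\text{ and }0<i<n.$$
\end{theo}
\begin{prf}
Assume $n\ge2$. The map $\Lambda=\Spec R(X)\to V$ is Lagrangian and is an embedding outside the vertex. The complement of the vertex is a $\C^*$-bundle over $X$. On it the class $H$ vanishes, and $K$ is the pullback of $K_X$. So the reflexive module $\bigoplus_jH^0(X,B(j))$ is half-canonical. Its local cohomology at the vertex in degree $i+1\ge2$ is $\bigoplus_jH^i(X,B(j))$.
\end{prf}

\section{Examples}\label{examples}

\subsection{Digression on earlier work}

The study of legendrian varieties in \cite{Bu1,LM} was motivated by the conjecture that contact Fano manifolds are homogeneous. Proofs of that conjecture have now appeared \cite{OpenAI,HLW}. They do not describe legendrian varieties in general, and they are not used here. Deformations of Lagrangian and legendrian singularities were studied in \cite{SvS,Hwang}, where conditions on depth or normality enter as assumptions.

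The closest results to theorem \ref{main} known to me come from Hodge theory. By a theorem of Saito, the associated graded sheaf of a Hodge module is a Cohen--Macaulay sheaf on a Lagrangian cone in a cotangent bundle. Ginzburg \cite{Ginzburg} applied this to the isospectral commuting variety, and Davis and Mason-Brown \cite{DMB} to nilpotent orbits. These proofs need a particular Hodge module, supplied by representation theory. Langer \cite{Langer}, extending a theorem of Simpson, proved that semistable reflexive Higgs sheaves with vanishing discriminant on projective manifolds are locally free. Theorem \ref{main} is local and requires no Hodge module, group action or compactness.

The operation $B\mapsto L\otimes B^p$ of section \ref{weyl} is a local relative of the Higgs--de Rham flow of Lan, Sheng and Zuo, which Langer uses and which rests on the work of Ogus and Vologodsky \cite{OV}. For smooth Lagrangian varieties, splitting modules and their limits at $\hbar=0$ were studied by Dodd \cite{Dodd} and Mundinger \cite{Mundinger}. The new steps here are the splitting across the singular point and its use to bound local cohomology.

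\subsection{The assumptions}

\begin{ex}
Theorem \ref{main} fails for maps which are immersive only in codimension 1.
\end{ex}
\begin{prf}
Let $\Lambda$ be the normal cone over an embedded abelian surface. It has trivial canonical sheaf and is not Cohen--Macaulay. Take general linear forms $x_1,x_2,x_3$ and let $J$ be their Jacobian with respect to a generator of $K$. Put $f=J^3$. The functions $\xi_j=\partial f/\partial x_j$ are regular, and $(x,\xi)$ is a Lagrangian map.

Near a general zero of $J$ there are coordinates $t,x_2,x_3$ with $x_1=t^2+g(x_2,x_3)$ and $J=wt$ for a unit $w$. Then $\xi_1=\frac32w^3t+O(t^2)$, so the map is an immersion there.
\end{prf}

\begin{ex}
The condition on $B$ in theorem \ref{vanishing} cannot be dropped, even for $B=\cO_X$.
\end{ex}
\begin{prf}
On the resolution of a Kummer quartic, let $C$ and $D$ be general plane sections of the quartic and of its dual. The blow up $X$ of the twelve points $C\cap D$ is a legendrian surface in $\P^5$ \cite{LM}. If $E$ is the exceptional divisor, then $H=C+D-E$ and $K_X=E$. The Koszul complex of $C\cap D$ gives $H^1(X,\cO(1))\simeq H^2(X,\cO)=\C$.
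\end{prf}

On this surface $K_X+H=C+D$ is divisible by 2, because the sum of the sixteen nodal curves $3C-D$ is. So the theorem does apply to $B=\frac12(C+D)$.

\subsection{The isospectral Hilbert scheme}

The following statement is known. It is part of Haiman's theorem \cite{Haiman}, which also asserts normality, and it was reproved in \cite{Ginzburg}. I include it to indicate the strength of theorem \ref{main}.

\begin{ex}
Let $\Lambda$ be the normalisation of the reduced fibre product of $\Hilb^r\C^2$ and $(\C^2)^r$ over the symmetric product. Then $\Lambda$ is Cohen--Macaulay, and so it is flat of degree $r!$ over $\Hilb^r\C^2$.
\end{ex}
\begin{prf}
The map $\Lambda\to\Hilb^r\C^2\times(\C^2)^r$ is Lagrangian for the difference of the symplectic forms. In suitable linear coordinates a curvilinear ideal has the form $(\prod(x-x_j),\,y-\varphi(x))$ with $\deg\varphi<r$. The $x_j$ and the coefficients of $\varphi$ are coordinates on $\Lambda$, so the map is an immersion over such ideals.

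Any other subscheme has a point of length at least 3, which is a condition of codimension 2. The punctual Hilbert schemes are irreducible with curvilinear general member \cite{Briancon}, so the non-curvilinear locus has codimension at least 3. Finally, $K$ is the ramification divisor of $\Lambda\to\Hilb^r\C^2$. Hence $2K$ is the pullback of the branch divisor, which is Cartier.
\end{prf}

\section{Subcanonical legendrian subvarieties}\label{subcanonical}

\subsection{Notation and first properties}

In this section $X\subset\P(V)=\P^{2n+1}$ is a smooth legendrian variety with $n\ge2$. Theorem \ref{vanishing} for $B=\cO_X$ gives:

\begin{cor}\label{section_ring}
If $X$ is subcanonical, for instance if it has Picard number one, then $H^i(X,\cO(j))=0$ for all $j$ and $0<i<n$. So $X$ has no non-zero holomorphic $i$-forms for $0<i<n$, and $R(X)$ is Cohen--Macaulay. If $K_X\simeq\cO(a)$, then $R(X)$ is Gorenstein.
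\end{cor}

I also need the standard description of legendrian deformations (compare \cite{Merkulov}). Let $Y$ be the cone over $X$ without the vertex. The Darboux coordinates $x_j,\xi_j$ and $f=\frac12\sum x_j\xi_j$ satisfy $df=\sum\xi_jdx_j$ on $Y$. By a \textbf{deformation} over a graded local Artin algebra I mean a flat $\C^*$-equivariant deformation of $Y$, together with extensions of $x_j,\xi_j,f$ of degrees $1,1,2$ which satisfy this equation in the relative differentials.

Locally on $X$, after a substitution, the $x_j$ are \'etale coordinates on $Y$. They trivialise the deformation of $Y$ in a unique way, and what remains is an arbitrary extension of $f$ of degree 2. So the liftings of a deformation along a small extension with ideal $I$ form a torsor under the degree 2 part of $\cO_Y\otimes I$, regarded as a sheaf on $X$. The difference of two liftings is
\begin{equation}\label{difference}
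\delta f-\sum\xi_j\,\delta x_j,
\end{equation}
where $\delta$ denotes the difference of the extensions. This expression depends neither on the trivialisation nor on the substitution.

\subsection{Extensions}

If $X'\subset\P(V')$ is legendrian and $W\subset V'$ is a general coisotropic subspace, then the image of $X'\cap\P(W)$ in $\P(W/W^\perp)$ is again legendrian. This is the construction of \cite{Bu2}, and it produces embeddings by incomplete linear systems. Buczy\'nski asks there whether it can be inverted, and he obtains $X$ from a component of a section of a bigger variety, usually singular. For subcanonical varieties it can be inverted until the linear system is complete.

\begin{theo}\label{extension}
Let $X$ be subcanonical and not linear, and put $r=h^0(X,\cO(1))-2n-2$. There are a legendrian variety $X'\subset\P(V')$ of dimension $n+r$ and a coisotropic subspace $W\subset V'$ with $W/W^\perp=V$ such that:
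\begin{itemize}
\item[(i)] $X'\cap\P(W)$ projects isomorphically onto $X$ and lies in the smooth locus of $X'$;
\item[(ii)] the normalisation of $X'$ has Cohen--Macaulay section ring and is mapped to $\P(V')$ by a complete linear system.
\end{itemize}
\end{theo}
\begin{prf}
A degenerate legendrian variety is a cone \cite[\S2]{Bu1}, so $X$ is non-degenerate. Complete $x_j,\xi_j$ to a basis of $H^0(X,\cO(1))$ by $y_1,\dots,y_r$. Take variables $t_1,\dots,t_r$ of degree 1 and the first order deformation whose class \eqref{difference} is $\sum y_lt_l$.

By corollary \ref{section_ring}, $H^1(Y,\cO)=0$. So the deformation extends over every $\C[t]/(t)^e$, and its rings of global functions are flat deformations of $R(X)$. They stabilise in each degree. The limit is a finitely generated graded ring $R^+$, free over $\C[t]$, with $R^+/(t)=R(X)$. Hence $R^+$ is a normal Cohen--Macaulay domain.

The locus where $\Spec R^+\to\A^r$ is not smooth is a closed cone which meets $\{t=0\}$ only at the vertex. So it has codimension at least $n+1$. On its complement the relative form $df-\sum\xi_jdx_j$ vanishes, since it vanishes to infinite order along $Y$. Therefore
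$$df=\sum\xi_jdx_j+\sum y_l^+dt_l,$$
where $y_l^+\in R_1^+$ by normality. By \eqref{difference}, $y_l^+$ restricts to $y_l$.

So $x,t,\xi,y^+$ form a basis of $R_1^+$. They define a finite map from $\Proj R^+$ onto a variety $X'$, which is legendrian for the form $\sum d\xi_j\wedge dx_j+\sum dy_l^+\wedge dt_l$. Let $W=\{t=0\}$. The scheme-theoretic preimage of $\P(W)$ is $X$, which is embedded. So the map is an embedding over a neighbourhood of $\P(W)$. This proves (i) and shows that $\Proj R^+$ is the normalisation of $X'$, which gives (ii).
\end{prf}

\subsection{Finiteness}

\begin{prop}\label{degree}
If $X$ is arithmetically Cohen--Macaulay, then its degree satisfies
$$d\le\prod_{j=1}^{n+1}\Big(1+\frac{n(n+2)}{3j}\Big).$$
\end{prop}
\begin{prf}
Put $c=n+1$ and write the Hilbert series of $X$ as $\sum h_it^i/(1-t)^c$. Let $\mu=\frac1d\sum ih_i$ and $D=K_X+cH$. The first identity of Landsberg and Manivel \cite[\S2.2]{LM} reads
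$$c_1(X)^2-2c_2(X)=cH^2-2DH.$$
With it, the second and third coefficients of the Hilbert polynomial, computed by Riemann--Roch, give
$$d\mu=\tfrac12DH^{n-1},\qquad\sum i^2h_i=\tfrac14D^2H^{n-2}+\tfrac13d\mu.$$
By the Hodge index theorem $D^2H^{n-2}\le4d\mu^2$, so
\begin{equation}\label{variance}
\frac1d\sum i^2h_i-\mu^2\le\frac\mu3.
\end{equation}

On the other hand, $h_i$ is the Hilbert function of a quotient of a polynomial ring in $c$ variables. Counting the monomials outside an initial ideal gives $(i+1)h_{i+1}\le(c+i)h_i$. In other words, $q_i=h_i/\binom{c-1+i}{i}$ does not increase. So the numbers
$$w_s=\frac{q_s-q_{s+1}}d\binom{c+s}c$$
are non-negative, and their sum is 1. Put $\sigma=\sum sw_s$. Summation by parts gives
$$\mu=\frac{c\,\sigma}{c+1},\qquad
\frac1d\sum i(i-1)h_i=\frac c{c+2}\sum s(s-1)w_s\ge\frac{c\,\sigma(\sigma-1)}{c+2}.$$
Hence the left side of \eqref{variance} is at least $\mu\frac{\sigma+c+1}{(c+1)(c+2)}$. It follows that $\sigma\le(c^2-1)/3=n(n+2)/3$.

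Finally, the function $s\mapsto\prod_{j=1}^c(1+s/j)^{-1}$ is convex, so
$$\frac1d=\sum w_s\binom{c+s}c^{-1}\ge\prod_{j=1}^c\Big(1+\frac\sigma j\Big)^{-1}.$$
\end{prf}

\begin{theo}\label{final}
Fix $n\ge2$. Up to the action of $\mathbf{Sp}(V)$, there are only finitely many smooth legendrian varieties in $\P^{2n+1}$ which are
\begin{itemize}
\item arithmetically Cohen--Macaulay, or
\item projectively normal and subcanonical.
\end{itemize}
\end{theo}
\begin{prf}
By corollary \ref{section_ring} the second class is contained in the first. By proposition \ref{degree} the degree is bounded. The smooth legendrian varieties of bounded degree are parametrised by a reduced subscheme $\cH$ of finite type in the Hilbert scheme.

The last step is a rigidity argument of the kind used in \cite{Hwang}. By \eqref{difference}, the tangent space to $\cH$ at $X$ embeds in $H^0(X,\cO(2))$. Identify $\mathfrak{sp}(V)$ with the space of quadrics, as in \cite{Bu1}. The Hamiltonian vector field of a quadric $q$ is sent to $\pm q|_X$. So if $X$ is projectively normal, $\mathfrak{sp}(V)$ maps onto the tangent space, and the orbit of $X$ is open in $\cH$. A scheme of finite type contains only finitely many open orbits.
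\end{prf}

The linear spaces and the subadjoint varieties, which are classified in \cite{Bu1}, belong to this finite list. I do not know whether it has any other members.

\begin{thebibliography}{99}

\bibitem{Arnold} V.~I. Arnold, \emph{Mathematical methods of classical mechanics}, Springer, 1989.

\bibitem{Artin} M. Artin, \emph{Algebraic approximation of structures over complete local rings}, Publ. Math. IH\'ES 36 (1969).

\bibitem{BMR} R. Bezrukavnikov, I. Mirkovi\'c, D. Rumynin, \emph{Localization of modules for a semisimple Lie algebra in prime characteristic}, Ann. of Math. 167 (2008).

\bibitem{Briancon} J. Brian\c con, \emph{Description de $\Hilb^n\C\{x,y\}$}, Invent. Math. 41 (1977).

\bibitem{BS} M. Brodmann, R. Sharp, \emph{Local cohomology}, Cambridge Univ. Press, 1998.

\bibitem{Bu1} J. Buczy\'nski, \emph{Properties of legendrian subvarieties of projective space}, arXiv:math/0503528.

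\bibitem{Bu2} J. Buczy\'nski, \emph{Hyperplane sections of Legendrian subvarieties}, arXiv:math/0701590.

\bibitem{DMB} D. Davis, L. Mason-Brown, \emph{Hodge theory, intertwining functors, and the Orbit Method for real reductive groups}, arXiv:2503.14794.

\bibitem{DI} P. Deligne, L. Illusie, \emph{Rel\`evements modulo $p^2$ et d\'ecomposition du complexe de de Rham}, Invent. Math. 89 (1987).

\bibitem{Dodd} C. Dodd, \emph{The $p$-cycle of holonomic D-modules and quantization of exact algebraic Lagrangians}, arXiv:1510.05734.

\bibitem{Elkik} R. Elkik, \emph{Solutions d'\'equations \`a coefficients dans un anneau hens\'elien}, Ann. Sci. \'ENS 6 (1973).

\bibitem{GS} P. Gille, T. Szamuely, \emph{Central simple algebras and Galois cohomology}, Cambridge Univ. Press, 2006.

\bibitem{Ginzburg} V. Ginzburg, \emph{Isospectral commuting variety, the Harish-Chandra $\mathcal D$-module, and principal nilpotent pairs}, arXiv:1108.5367.

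\bibitem{Haiman} M. Haiman, \emph{Hilbert schemes, polygraphs and the Macdonald positivity conjecture}, J. Amer. Math. Soc. 14 (2001).

\bibitem{HLW} Z. Hu, K. Liu, X. Wan, \emph{Transverse rational curves and the homogeneity of contact Fano manifolds}, arXiv:2610.38736.

\bibitem{Hwang} J.-M. Hwang, \emph{Rigidity properties of holomorphic Legendrian singularities}, arXiv:1805.03349.

\bibitem{dJ} A.~J. de Jong, \emph{Crystalline Dieudonn\'e module theory via formal and rigid geometry}, Publ. Math. IH\'ES 82 (1995).

\bibitem{Keel} S. Keel, \emph{Basepoint freeness for nef and big line bundles in positive characteristic}, Ann. of Math. 149 (1999).

\bibitem{KOS} M.-A. Knus, M. Ojanguren, D. Saltman, \emph{On Brauer groups in characteristic $p$}, in Lecture Notes in Math. 549, Springer, 1976.

\bibitem{Kollar} J. Koll\'ar, \emph{Grothendieck--Lefschetz type theorems for the local Picard group}, J. Ramanujan Math. Soc. 28A (2013).

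\bibitem{LM} J.~M. Landsberg, L. Manivel, \emph{Legendrian varieties}, arXiv:math/0407279.

\bibitem{Langer} A. Langer, \emph{Nearby cycles and semipositivity in positive characteristic}, arXiv:1902.05745.

\bibitem{Merkulov} S. Merkulov, \emph{Existence and geometry of Legendre moduli spaces}, Math. Z. 226 (1997).

\bibitem{Mundinger} J. Mundinger, \emph{Quantization of restricted Lagrangian subvarieties in positive characteristic}, arXiv:2106.09912.

\bibitem{OV} A. Ogus, V. Vologodsky, \emph{Nonabelian Hodge theory in characteristic $p$}, Publ. Math. IH\'ES 106 (2007).

\bibitem{OpenAI} OpenAI, \emph{Contact Fano manifolds and the LeBrun--Salamon conjecture}, preprint, 2026.

\bibitem{SvS} C. Sevenheck, D. van Straten, \emph{Rigid and complete intersection Lagrangian singularities}, arXiv:math/0311503.

\end{thebibliography}

\end{document}
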